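\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[text={16cm,24cm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{note}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hi}{\mathscr{H}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\Pairs}{\mathcal{P}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title[Virial expansion for zero-range interactions]{Convergence of the virial expansion\\ for quantum gases with zero-range interactions}
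\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider three-dimensional quantum gases with zero-range interactions of arbitrary, possibly infinite, scattering length. We treat Bose and multicomponent Fermi gases, where collapse is prevented by a three-body term in the boundary condition, and the two-component Fermi gas, which needs no such term. At every temperature we prove that the fugacity and virial series of the pressure have a positive radius of convergence. At small fugacity, correlations decay exponentially and there is no off-diagonal long-range order. In particular, the unitary Fermi gas is normal above a universal multiple of its Fermi temperature. The proof is a cluster expansion without path integrals, in which the cancellations come from the finite propagation speed of the $N$-body wave equation.
\end{abstract}
\maketitle

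\begin{footnotesize}
\emph{Keywords: Zero-range interactions; Unitary gases; Cluster expansion.}

\emph{MSC 2020: 82B10; 81V70; 81Q10; 82B21.}
\end{footnotesize}

\section{Introduction}

Atomic gases near a Feshbach resonance are described by Hamiltonians with zero-range interactions. When the scattering length is infinite (the unitary gas) there is no small coupling constant, and the main systematic tool is the expansion of the pressure in powers of the fugacity (\cite{HM}). Its third coefficient has been computed for fermions and for bosons (\cite{LHD}, \cite{CW}), and for fermions the third and fourth have been measured (\cite{N}); see \cite{C} for the open questions in this area. To our knowledge, it has not been proved that the series converges, or that a unitary gas has a normal phase at all. The second question belongs to the problem of bounding the superfluid critical temperature from above in dimension three, raised in \cite{HVR}.

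For regular potentials $V$ there are two classical approaches. Ginibre (\cite{G}, see also \cite{PU}) uses the Feynman--Kac formula and needs $V$ to be stable as a classical potential. Brydges and Federbush (\cite{BF}) allow stability to be a quantum effect, but require $\Ham_0+4V\geq -BN$, where $\Ham_0$ is the kinetic energy. For a resonant potential of range $r$, both stability constants are at least of order $r^{-2}$, because of a single pair of particles. Hence neither result survives the zero-range limit.

There is also an obstruction in the model itself. In dimension three, the purely two-body boundary condition makes the energy of three bosons unbounded from below (the Thomas effect, see \cite{MF}). For two species of fermions the situation is better. The energy form was introduced in \cite{DFT}, \cite{FiT}, and lower bounds for $N+1$ and $2+2$ particles are proved in \cite{MS1}, \cite{MS2}.

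Developing a suggestion in \cite{MF} and the three-body analysis of \cite{BCFT}, Ferretti and Teta \cite{FeT1} removed the Thomas effect for $N$ bosons coupled to an impurity. Their idea is to let the inverse scattering length of a pair diverge like $\gamma/r$ when a third particle is at distance $r$. For $\gamma$ large enough, this term controls the negative off-diagonal part of the quadratic form of the charges. They treated the Bose gas in \cite{FeT2}, with an additional four-body term. For stabilization by regular three-body potentials, see \cite{TV}.

Here we use the idea of \cite{FeT1} to do statistical mechanics. Two features of the regularization matter for us. It bounds the number of states, and not only the energy, uniformly in the number of particles. It is also local in configuration space and has finite range. We shall show that these properties suffice for a convergent cluster expansion.

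We consider $q$ species of particles of mass $\frac12$, all bosons or all fermions. Given $\bN=(N_1,\dots,N_q)$ and $N=\sum_sN_s$, let $\mathfrak S$ be the group of permutations preserving the species, and let $\Hi_\bN\subset L^2(\R^{3N})$ be the corresponding symmetric or antisymmetric subspace. The set $\Pairs$ of interacting pairs consists of all pairs for bosons, and of the pairs of different species for fermions. For $\sigma=\{i,j\}\in\Pairs$ we put
\[
r_\sigma=|x_i-x_j|,\qquad x_\sigma=\tfrac12(x_i+x_j),\qquad \pi_\sigma=\{r_\sigma=0\}.
\]
The Hamiltonian acts as $\Ham_0=-\sum_i\Delta_{x_i}$ outside the planes $\pi_\sigma$, with the boundary conditions
\begin{equation}\label{BC}
\psi=\xi_\sigma\Big(\frac1{r_\sigma}+A_\sigma\Big)+o(1)\quad(r_\sigma\to0),\qquad
A_\sigma=\alpha+\gamma\sum_{k\notin\sigma}\frac{\theta(|x_k-x_\sigma|)}{|x_k-x_\sigma|}.
\end{equation}
The function $\xi_\sigma$ on $\pi_\sigma$ is called the charge, and $-1/\alpha$ is the scattering length. We allow any $\alpha\in\R$ and study two cases.

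\begin{itemize}
\item[(R)] \emph{Regularized gases.} The statistics and $q$ are arbitrary and $\gamma>1$. The function $\theta\geq0$ is bounded, measurable, supported in $[0,b]$, and tends to $1$ at the origin. We fix $r_0>0$ such that $\gamma\theta\geq\frac{1+\gamma}2$ on $(0,r_0]$.
\item[(F)] \emph{The two-component Fermi gas.} Here $q=2$ and $\gamma=0$, and we set $b=0$, $r_0=\infty$. The exclusion principle takes over the role of the three-body term.
\end{itemize}

In both cases we prove that the pressure is analytic at small fugacity and that the gas is then in a normal phase.

\medskip
\noindent The following notation is used throughout.

\noindent - $p_i=-i\nabla_{x_i}$, $\alpha_-=\max\{-\alpha,0\}$, and $\beta=1/T$ is the inverse temperature.

\noindent - A set or function on $\R^{3N}$ is \emph{invariant} if it is invariant under $\mathfrak S$.

\noindent - The measure on $\pi_\sigma$ is $dx_\sigma\prod_{k\notin\sigma}dx_k$. On $\{r_\sigma=\eps\}$ we use its product with the area measure of the sphere of radius $\eps$.

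\noindent - $\one_E$ is multiplication by the indicator of $E$, and $\|\cdot\|_1$ is the trace norm.

\section{Main results and strategy of the proof}

Let $\Sigma$ be the set of configurations where a pair of $\Pairs$ and a third particle occupy the same point. For $\Omega\subset\R^3$ open, let
\[
\D(\Omega)=\Big\{\psi\in\Hi_\bN\ \Big|\ \psi\prod_{\sigma\in\Pairs}r_\sigma\text{ is Lipschitz, with compact support in }\Omega^N\setminus\Sigma\Big\}.
\]
For $\psi\in\D(\Omega)$ we set $\xi_\sigma=(r_\sigma\psi)|_{\pi_\sigma}$. With $D_\eps=\{\min_\sigma r_\sigma>\eps\}$, the energy form associated with \eqref{BC} is
\begin{equation}\label{Q}
Q[\psi]=\lim_{\eps\to0}\bigg[\int_{D_\eps}|\nabla\psi|^2-\frac2\eps\sum_{\sigma}\int_{\partial D_\eps\cap\{r_\sigma=\eps\}}|\psi|^2\bigg]+8\pi\sum_\sigma\int_{\pi_\sigma}A_\sigma|\xi_\sigma|^2 .
\end{equation}
Unlike a regular potential, the interaction cannot be controlled by a fraction of $\Ham_0$. The following a priori estimate is our substitute. We know of no published statement in this form, so we include a proof.

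\begin{prop}\label{apriori}
In cases (R) and (F) there is $\kappa>0$, depending only on $\gamma$, such that for all $\bN$ and all finite $L$ with $0<L\leq\min\{r_0,1/\alpha_-\}$,
\begin{equation}\label{lower}
Q[\psi]\geq \frac1{L^{2}}\sum_{i=1}^N\big\langle\psi,\big(\kappa|Lp_i|^{1/2}-\kappa^{-1}\big)\psi\big\rangle,\qquad\psi\in\D(\R^3).
\end{equation}
Moreover, $Q$ is closable on $\D(\Omega)$ for every open $\Omega$.
\end{prop}

The closure defines the Hamiltonian $\Ham_\Omega$ with Dirichlet conditions on $\partial\Omega$. We use the same symbol for its direct sum over $\bN$, which acts on the Fock space over $\Omega$. Let $B\geq0$ be the smallest constant such that $\Ham_{\R^3}+BN\geq0$ for all $\bN$. Given $\beta$, we set
\begin{equation}\label{lengths}
L=\min\{\sqrt\beta,\,r_0,\,1/\alpha_-\},\qquad \ell=\max\{\sqrt\beta,\,b\}.
\end{equation}

A \emph{cell} is a closed cube $\Box=\ell(n+[0,1]^3)$ with $n\in\mathbb Z^3$. For a finite set $S$ of cells, $|S|$ is its cardinality, $\Omega_S$ is the interior of the union of its cells, and $\Ham_S=\Ham_{\Omega_S}$. The partition function is
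\[
Z(S)=\sum_{\bN}z^{\bN}\Tr_{\bN}e^{-\beta\Ham_S},\qquad z^\bN=z_1^{N_1}\cdots z_q^{N_q},\qquad Z(\emptyset)=1 .
\]
The limit $\Lambda\to\infty$ is taken along sets of cells forming cubes that increase to $\R^3$.

\begin{theo}\label{main1}
In cases (R) and (F) there are $c,c'\in(0,1)$, depending only on $q$ and $\gamma$, with the following property. For $\beta>0$ let
\begin{equation}\label{z0}
z_*=c\,(L/\ell)^3e^{-\beta B}.
\end{equation}
On the polydisc $\max_s|z_s|<z_*$ the functions $Z(\Lambda)$ are analytic and have no zeros, and the limit
\[
\beta p(z)=\lim_{\Lambda\to\infty}\frac{\log Z(\Lambda)}{\ell^3|\Lambda|}
\]
exists uniformly and satisfies $|\beta p|\leq\ell^{-3}$. Hence every cluster coefficient has a thermodynamic limit, and the fugacity series converges to the pressure in this polydisc.

The virial series, in powers of the densities $\rho_s=z_s\partial_{z_s}\beta p$, converges for $\max_s|\rho_s|<c'z_*^2\beta^{-3/2}$.
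\end{theo}

For positive fugacities let $\langle\cdot\rangle_\Lambda$ be the Gibbs state. Its $k$-body reduced density matrix is defined by $\langle u,\Gamma^{(k)}_\Lambda v\rangle=\langle a(v)^*a(u)\rangle_\Lambda$. Here $u,v\in L^2(\R^3;\C^q)^{\otimes k}$, and $a(u)$ is the product of $k$ annihilation fields integrated against $\bar u$. Off-diagonal long-range order means that some $\Gamma^{(k)}_\Lambda$ has an eigenvalue at least of the order of the volume (\cite{Y}). A \emph{local observable} is a bounded operator that conserves the particle numbers and acts only on the Fock space over finitely many cells.

\begin{theo}\label{main2}
Let $0<z_s<z_*$ for all $s$.

\noindent i) For every $k$ one has $\sup_\Lambda\|\Gamma^{(k)}_\Lambda\|<\infty$. Thus there is no condensation of particles, of pairs or of larger clusters.

\noindent ii) The limit $\langle O\rangle=\lim_{\Lambda\to\infty}\langle O\rangle_\Lambda$ exists for every local observable. If $O,O'$ are localized in sets of cells $R,R'$ at distance $d\ell$, then
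\[
|\langle OO'\rangle-\langle O\rangle\langle O'\rangle|\leq C\,\|O\|\,\|O'\|\,e^{-d/5},
\]
where $C$ depends only on $|R|$ and $|R'|$.
\end{theo}

\begin{cor}\label{Tc}
In case (F) there is a universal constant $C$ such that, for all densities $\rho_1,\rho_2>0$, both theorems apply whenever
\[
T\geq\max\big\{C(\rho_1+\rho_2)^{2/3},\ \alpha_-^2\big\}.
\]
In particular, at unitarity and for all negative scattering lengths, the superfluid critical temperature is at most a universal multiple of the Fermi temperature.
\end{cor}

Let us comment on \eqref{z0}. With $z_s=e^{\beta\mu}$, every $\mu<-B$ is covered at low temperature. This threshold is the right one. If $\mu>-B$, some normalized $\psi\in\D(\R^3)$ has $Q[\psi]<\mu N$. Placing distant copies of $\psi$ on a lattice bounds $p$ from below by a positive constant independent of $\beta$, so the estimate $\beta p\leq\ell^{-3}$ fails for large $\beta$.

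The results also have limits. Our constants are far too crude to be compared with experiment, and we do not claim that the condition $\gamma>1$ is optimal. Corollary \ref{Tc} does not bound the critical temperature by the Fermi temperature uniformly in the limit $\alpha\to-\infty$ of tightly bound pairs.

\medskip
The proof is organized as follows. In section \ref{secLocal} we give a local expression for $Q$, and in section \ref{secLower} we prove proposition \ref{apriori}.

As in \cite{BF}, the expansion is generated by Dirichlet decoupling. Its terms are alternating sums of the operators $e^{-\beta\Ham_{S'}}$ over subsets $S'$ of a set $S$. If there are many particles per cell, such a term is small because of the fugacity. If there are few, a path integral would give smallness by showing that only paths visiting every cell contribute. In section \ref{secWave} we obtain this conclusion without paths: the same alternating sum of wave propagators \emph{vanishes identically} for a long time. Passing from the wave equation to the heat kernel is a device of Cheeger, Gromov and Taylor \cite{CGT}. The new point is its use for differences of arbitrarily high order, with the correct dependence on $N$.

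In section \ref{secKey} we turn this into a trace norm estimate, and in section \ref{secProof} we prove the theorems. The appendix states the three general results that we use.

\section{Local expression of the quadratic form}\label{secLocal}

Symmetry plays no role in this section. Let $X_0\notin\Sigma$ and $M=\{\sigma\in\Pairs\mid r_\sigma(X_0)=0\}$. The pairs in $M$ are disjoint, so $J=\prod_{\sigma\in M}r_\sigma^{-1}$ is locally square integrable and harmonic outside the planes. A \emph{chart} is an open ball centred at $X_0$ whose closure meets neither $\Sigma$ nor any $\pi_\sigma$ with $\sigma\notin M$. In a chart the functions $A_\sigma|_{\pi_\sigma}$ are bounded, and every $\psi\in\D(\R^3)$ has the form $J\varphi$ with $\varphi$ Lipschitz.

\begin{lemma}
The limit in \eqref{Q} exists. If $\psi=J\varphi$ and $\psi'=J\varphi'$ in a chart that contains the support of $\psi'$, then
\begin{equation}\label{chart}
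Q[\psi',\psi]=\int J^2\,\nabla\bar\varphi'\cdot\nabla\varphi+8\pi\sum_{\sigma\in M}\int_{\pi_\sigma}A_\sigma\bar\xi'_\sigma\xi_\sigma .
\end{equation}
For every real, bounded, Lipschitz function $f$,
\begin{equation}\label{IMS}
\Re Q[f^2\psi,\psi]=Q[f\psi]-\big\||\nabla f|\psi\big\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla\bar\psi'\cdot\nabla\psi=J^2\nabla\bar\varphi'\cdot\nabla\varphi+\nabla J\cdot\nabla(J\bar\varphi'\varphi)$. Integrate the last term by parts over $D_\eps$. In the relative coordinate of $\sigma$ the kinetic energy carries a factor $2$, and $\partial J/\partial r_\sigma=-J/r_\sigma$. Thus the boundary terms are exactly those subtracted in \eqref{Q}, which gives \eqref{chart}. A partition of unity then gives the existence of the limit in general. Identity \eqref{IMS} already holds at fixed $\eps$, with the last norm taken over $D_\eps$.
\end{proof}

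In polar coordinates the weight $r_\sigma^{-2}$ cancels the Jacobian. The one-dimensional Sobolev inequality along rays therefore gives, for $\psi$ supported in a chart and any $\delta>0$,
\begin{equation}\label{trace}
\|\xi_\sigma\|^2\leq\delta\int J^2|\nabla\varphi|^2+C_\delta\|\psi\|^2 .
\end{equation}
For such $\psi$ and $C$ large, $Q[\psi]+C\|\psi\|^2$ is thus equivalent to $\int J^2(|\nabla\varphi|^2+|\varphi|^2)$.

\section{Lower bounds}\label{secLower}

By scaling, it suffices to prove \eqref{lower} for $L=1$, assuming $\alpha\geq-1$ and $r_0\geq1$.

\subsection{The regularized gases}
We freeze all particles but one, and apply the compensation mechanism of \cite{FeT1} to the resulting point interactions. Fixed centres with couplings of this type appear in \cite{FeT3}; see also the Dirichlet forms of \cite{AHS}.

Fix $i$ and the positions $Y$ of the other particles, which we may assume distinct. Let $y_k$ run over the positions of the particles with $\{i,k\}\in\Pairs$. For $u=\psi(\cdot,Y)$, with charges $\xi_k\in\C$ at the points $y_k$, put
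\[
\mathfrak q_{i,Y}[u]=\lim_{\eps\to0}\bigg[\int_{\min_k|x-y_k|>\eps}|\nabla u|^2-\frac1\eps\sum_k\int_{|x-y_k|=\eps}|u|^2\bigg]+4\pi\sum_kA_{\{i,k\}}|\xi_k|^2 .
\]
Then
\begin{equation}\label{split}
Q[\psi]=\sum_{i=1}^N\int dY\,\mathfrak q_{i,Y}[\psi(\cdot,Y)].
\end{equation}
Indeed, it is enough to compare the sesquilinear forms in a chart. There the $i$-th term on the right is the part of \eqref{chart} containing $\nabla_{x_i}$, plus half of the charge term of the pair containing $i$, if there is one.

Suppose first that $u$ is supported in a ball of diameter $1$. Only the points $y_k$ in this ball, say $n$ of them, carry a charge, and the sums below run over them. Let $g(x)=e^{-2|x|}/|x|$. Then $w=u-\sum_k\xi_kg(\cdot-y_k)$ belongs to $H^1(\R^3)$, and Green's formula gives the usual expression (see \cite{AGHH})
\begin{align*}
\mathfrak q_{i,Y}[u]+4\|u\|^2={}&\|\nabla w\|^2+4\|w\|^2\\
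&+4\pi\sum_k(A_{\{i,k\}}+2)|\xi_k|^2-4\pi\sum_{k\neq l}\bar\xi_k\xi_l\,g(y_k-y_l).
\end{align*}
The last sum is at most $\sum_{k\neq l}|\xi_k|^2/|y_k-y_l|$. Since $\theta\geq0$ and $|y_k-y_l|\leq1\leq r_0$, the second line is at least
\[
4\pi\sum_k|\xi_k|^2\Big(1+\frac{\gamma-1}2\sum_{l\neq k}\frac1{|y_k-y_l|}\Big)\geq c\,n\sum_k|\xi_k|^2\geq c\Big(\sum_k|\xi_k|\Big)^2 .
\]
As $g\in H^{1/4}(\R^3)$, we obtain $\mathfrak q_{i,Y}[u]+4\|u\|^2\geq c\|u\|^2_{H^{1/4}}$, with $c>0$ depending only on $\gamma$.

For general $u$, take lattice translates $\chi_j$ of a smooth function supported in a ball of diameter $1$, with $\sum_j\chi_j^2=1$. The map $(v_j)\mapsto\sum_j\chi_jv_j$ is bounded from $\bigoplus_jH^s$ to $H^s$ for $s=0,1$, hence for $s=\frac14$. The analogue of \eqref{IMS} now gives
\[
\mathfrak q_{i,Y}[u]+C\|u\|^2\geq c\sum_j\|\chi_ju\|^2_{H^{1/4}}\geq c'\|u\|^2_{H^{1/4}} .
\]
Together with \eqref{split}, this proves \eqref{lower} in case (R).

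\subsection{The two-component Fermi gas}
Let $a_1,a_2$ be the annihilation operators of the two species. For $\Psi\in\Hi_\bN$ define the one-body density matrices by $\langle f,\varrho_sf\rangle=\|a_s(f)\Psi\|^2$. The next lemma is an instance of the Heinz--Kato inequality. The replacement of a pair amplitude by its operator modulus is in the spirit of \cite{L}.

\begin{lemma}\label{pair}
For real $f\in L^2(\R^3)$,
\[
\|a_2(f)a_1(f)\Psi\|^2\leq\langle f,\varrho_1^{1/2}f\rangle\,\langle f,\varrho_2^{1/2}f\rangle .
\]
\end{lemma}

\begin{proof}
For a unit vector $\Psi'$ define the operator $G$ by $\langle u,Gv\rangle=\langle\Psi',a_2(\bar v)a_1(u)\Psi\rangle$. For fermions $\|a_s(u)\|=\|u\|$, so $GG^*\leq\varrho_1$ and $G^*G\leq\bar\varrho_2$, where the bar denotes complex conjugation. The polar decomposition gives $|\langle f,Gf\rangle|^2\leq\langle f,|G^*|f\rangle\langle f,|G|f\rangle$. Now use the operator monotonicity of the square root and take the supremum over $\Psi'$.
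\end{proof}

For $\sigma=\{i,j\}$ let $K_\sigma=-\Delta_{x_i}-\Delta_{x_j}$. For small $\eps>0$ and $\Psi\in\Hi_\bN\cap H^1$, set
\begin{gather*}
I_\eps=\int\frac{dk}{(2\pi)^3}\frac{e^{-4\eps k^2}}{2k^2},\qquad \frac1{g_\eps}=I_\eps+\frac\alpha{8\pi},\\
Q_\eps[\Psi]=\|\nabla\Psi\|^2-g_\eps\sum_\sigma\big\|(e^{-\eps K_\sigma}\Psi)|_{\pi_\sigma}\big\|^2 .
\end{gather*}

\noindent\emph{Step 1.} We show that, with a universal constant $C_0$ and for all small $\eps$,
\begin{equation}\label{Qeps}
Q_\eps[\Psi]\geq\frac12\sum_i\big\langle\Psi,(|p_i|^{1/2}-C_0)\Psi\big\rangle .
\end{equation}
For $C_0>1$ the function $m(s)=s+C_0-(s+1)^{1/4}$ is positive and increasing on $[0,\infty)$. The function $(2k^2)^{-1}-m(2k^2)^{-1}$ is integrable on $\R^3$, and its integral tends to $+\infty$ with $C_0$. So we can fix $C_0$ such that, for all small $\eps$,
\[
\int\frac{dk}{(2\pi)^3}\frac{e^{-4\eps k^2}}{m(2k^2)}\leq I_\eps-\frac1{8\pi}\leq\frac1{g_\eps}.
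\]
Let $K=-\Delta$ on $\R^6$. In terms of the total and relative momenta its symbol is $P^2/2+2k^2$. The Cauchy--Schwarz inequality in $k$ at fixed $P$ yields
\begin{equation}\label{two}
g_\eps\int dy\,|(e^{-\eps K}u)(y,y)|^2\leq\langle u,m(K)u\rangle,\qquad u\in H^1(\R^6).
\end{equation}

Let $u_s$ be the integral kernel of $\varrho_s^{1/2}$. It is hermitian, so $\|\nabla\Psi\|^2=\frac12\sum_s\langle u_s,Ku_s\rangle$. With $f_y=e^{\eps\Delta}(\cdot,y)$, lemma \ref{pair} gives
\[
\sum_\sigma\big\|(e^{-\eps K_\sigma}\Psi)|_{\pi_\sigma}\big\|^2=\int dy\,\|a_2(f_y)a_1(f_y)\Psi\|^2\leq\frac12\sum_s\int dy\,|(e^{-\eps K}u_s)(y,y)|^2 .
\]
By \eqref{two}, $Q_\eps[\Psi]\geq\frac12\sum_s\langle u_s,((K+1)^{1/4}-C_0)u_s\rangle$, which implies \eqref{Qeps}.

\smallskip
\noindent\emph{Step 2.} We reduce \eqref{lower} to simple test functions. By Fatou's lemma, we may replace $\psi$ by approximations along which both $\psi$ and $Q[\psi]$ converge.

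For disjoint pairs $\sigma,\nu$, the radial part of the measure in \eqref{chart} is $dr_\sigma dr_\nu$, and a point has zero capacity in the plane. Multiplying by logarithmic cutoffs in the variables $r_\sigma^2+r_\nu^2$, we may thus assume that $\psi$ vanishes near all intersections of two planes. Then each $\xi_\sigma$ is Lipschitz, and
\begin{equation}\label{core}
\psi=w+v,\qquad v=\sum_\sigma v_\sigma,\qquad v_\sigma=\xi_\sigma\,\frac{\chi(r_\sigma)}{r_\sigma}.
\end{equation}
Here $\chi$ is a smooth cutoff equal to $1$ near $0$, with support so small that the support of $v_\sigma$ meets no other plane. The function $w$ has no charges, is bounded and lies in $H^1$. Mollifying the $\xi_\sigma$ at fixed $w$, we may also assume that they are smooth. These operations preserve antisymmetry.

We now have $\Ham_0v_\sigma=8\pi\xi_\sigma\delta_\sigma+h_\sigma$, where $\delta_\sigma=\delta(x_i-x_j)$ and $h_\sigma\in L^2$. With $h=\sum_\sigma h_\sigma$, an integration by parts in \eqref{chart} gives
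\begin{equation}\label{Qcore}
Q[\psi]=\|\nabla w\|^2+2\Re\langle h,w\rangle+\langle h,v\rangle+8\pi\alpha\sum_\sigma\|\xi_\sigma\|^2,
\end{equation}
and shows that $\langle h,v\rangle$ is real.

\smallskip
\noindent\emph{Step 3.} Let $v^\eps=\sum_\sigma e^{-\eps K_\sigma}v_\sigma$, $h^\eps=\sum_\sigma e^{-\eps K_\sigma}h_\sigma$ and $\psi^\eps=w+v^\eps$. Then $\psi^\eps\in\Hi_\bN\cap H^1$ and $\psi^\eps\to\psi$ in $L^2$. Apply the inequality
\[
-g_\eps\|F\|^2\leq g_\eps^{-1}\|8\pi\xi_\sigma\|^2-2\Re\langle8\pi\xi_\sigma,F\rangle
\]
to each interaction term of $Q_\eps[\psi^\eps]$, and use $8\pi\xi_\sigma\delta_\sigma=\Ham_0v_\sigma-h_\sigma$. This gives
\[
Q_\eps[\psi^\eps]\leq\|\nabla w\|^2+2\Re\langle h^\eps,\psi^\eps\rangle-\|\nabla v^\eps\|^2+\frac{(8\pi)^2}{g_\eps}\sum_\sigma\|\xi_\sigma\|^2 .
\]
Moreover,
\[
\|\nabla v^\eps\|^2=\langle h^\eps,v^\eps\rangle+8\pi\sum_{\sigma,\nu}\big\langle\xi_\sigma,(e^{-\eps(K_\sigma+K_\nu)}v_\nu)|_{\pi_\sigma}\big\rangle .
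\]
The terms with $\nu\neq\sigma$ tend to zero, since $v_\nu$ is supported at a positive distance from $\pi_\sigma$. The term with $\nu=\sigma$ is
\[
8\pi\big\langle\xi_\sigma,e^{\eps\Delta_{x_\sigma}}\xi_\sigma\big\rangle\,\big(e^{4\eps\Delta}(\chi/r)\big)(0)=(8\pi)^2I_\eps\|\xi_\sigma\|^2+O(\sqrt\eps).
\]
Comparing with \eqref{Qcore}, we find $\limsup_{\eps\to0}Q_\eps[\psi^\eps]\leq Q[\psi]$. Now \eqref{Qeps} and Fatou's lemma prove \eqref{lower} in case (F).

\begin{note}
The function $v_\sigma$ differs from the potential $8\pi(\Ham_0+1)^{-1}\xi_\sigma\delta_\sigma$ by an element of $H^2$, and on the functions \eqref{core} the form $Q$ is that of \cite{FiT}, \cite{MS2}. These functions are dense in its domain for the $H^1\times H^{1/2}$ norm of regular part and charge. So (F) is the usual model. We shall not need this identification.
\end{note}

\subsection{The Hamiltonians}
By \eqref{lower}, $\|\psi\|_Q^2=Q[\psi]+(CN+1)\|\psi\|^2$ defines a norm dominating $\|\psi\|$ for $C$ large. If $f$ is invariant and Lipschitz with $|f|\leq\frac12$, adding \eqref{IMS} for $f$ and for $\sqrt{1-f^2}$ gives
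\begin{equation}\label{mult}
\|f\psi\|_Q\leq C_f\|\psi\|_Q .
\end{equation}
By homogeneity this holds for every bounded, invariant, Lipschitz $f$.

\begin{proof}[End of the proof of proposition \ref{apriori}]
Let $(\psi_n)$ be Cauchy for $\|\cdot\|_Q$, with $\psi_n\to0$ in $L^2$. Closability follows if $Q[\psi',\psi_n]\to0$ for every $\psi'\in\D(\Omega)$.

We may assume that $\psi'$ is supported in the orbit of a chart whose images under $\mathfrak S$ coincide or are disjoint. Let $f$ be an invariant cutoff supported in this orbit and equal to $1$ near the support of $\psi'$. By \eqref{mult}, $(f\psi_n)$ is Cauchy for $\|\cdot\|_Q$. Write $f\psi_n=J\varphi_n$ in the chart. By \eqref{trace}, $\nabla\varphi_n$ converges in $L^2(J^2dX)$. The limit is zero, because $J$ is bounded below and $\varphi_n\to0$ in $L^2$. Hence $Q[\psi',\psi_n]=Q[\psi',f\psi_n]\to0$.
\end{proof}

Relations \eqref{lower}, \eqref{IMS} and \eqref{mult} extend to the closure. By \eqref{lower}, $\Ham_S$ has compact resolvent in each sector. By the min-max principle, its eigenvalues decrease when $S$ increases.

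\begin{lemma}\label{factor}
If no cell of $S_1$ touches a cell of $S_2$, then $\Ham_{S_1\cup S_2}=\Ham_{S_1}\otimes1+1\otimes\Ham_{S_2}$ under the canonical factorization of Fock space.
\end{lemma}

\begin{proof}
The sets $\Omega_{S_1}$ and $\Omega_{S_2}$ are at distance at least $\ell\geq b$. So a particle in one of them neither meets a particle in the other nor affects the coupling $A_\sigma$ of a pair there. By \eqref{chart}, the two forms agree on the algebraic tensor product of $\D(\Omega_{S_1})$ and $\D(\Omega_{S_2})$, which is a form core for the right-hand side. It is also a core for the left-hand side: mollify $\psi\prod_\sigma r_\sigma$, approximate the result in $C^1$ by sums of products, and symmetrize.
\end{proof}

\section{Finite propagation speed}\label{secWave}

We fix $\bN$ with $N\geq1$. Let $P_S=\one_{\Omega_S^N}$, and define on $\Hi_\bN$
\[
\mathcal C_S(t)=\cos\big(t\sqrt{\Ham_S+BN}\big)P_S .
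\]
Note that $\Omega_{S\setminus\{\Box\}}=\Omega_S\setminus\Box$. For $E\subset\R^{3N}$, let $E_t$ denote its closed $t$-neighbourhood.

\begin{lemma}\label{speed}
Let $E$ be compact and invariant, and let $t\geq0$.

\noindent i) $\mathcal C_S(t)\one_E=\one_{E_t}\mathcal C_S(t)\one_E$.

\noindent ii) Let $\Box\in S$ and $S'=S\setminus\{\Box\}$. If in every configuration of $E$ all particles are at distance larger than $t$ from $\Box$, then $\mathcal C_S(t)\one_E=\mathcal C_{S'}(t)\one_E$.
\end{lemma}

\begin{proof}
i) Let $u(s)=e^{-s(\Ham_S+BN)}\psi$, and let $f$ be real, bounded, invariant and Lipschitz. By \eqref{IMS} and $\Ham_S+BN\geq0$,
\[
\frac d{ds}\|e^fu(s)\|^2\leq2\|\nabla f\|_\infty^2\|e^fu(s)\|^2 .
\]
Let $F,F'$ be invariant sets at distance $d$. The choice $f=\frac d{2s}\min\{d,\operatorname{dist}(\cdot,F)\}$ gives
\[
\big\|\one_{F'}e^{-s(\Ham_S+BN)}\one_F\big\|\leq e^{-d^2/4s}.
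\]
Restriction to a measurable fundamental domain identifies $P_S\Hi_\bN$ with $L^2(\Omega_S^N/\mathfrak S)$, and preserves multiplication by invariant functions. So theorem \ref{Sik} applies, with the quotient metric, and gives the claim.

ii) By compactness the distance exceeds $t+3\eta$ for some $\eta>0$. We have $P_S\one_E=P_{S'}\one_E$, and every vector in the range of this projection is an $L^2$ limit of functions $\psi\in\D(\Omega_{S'})$ supported in $E_\eta$. For such $\psi$ and $0\leq s\leq t$, the function $u(s)=\mathcal C_S(s)\psi$ lies in the form domain of $\Ham_S$. By i) it is supported in $E_{t+\eta}$.

Let $f$ be an invariant Lipschitz cutoff, equal to $1$ on $E_{t+\eta}$ and to $0$ outside $E_{t+2\eta}$. It maps $\D(\Omega_S)$ into $\D(\Omega_{S'})$, so by \eqref{mult} the function $u(s)=fu(s)$ lies in the form domain of $\Ham_{S'}$. If $\phi$ is an eigenvector of $\Ham_{S'}+BN$ with eigenvalue $\omega^2$, then $y(s)=\langle\phi,u(s)\rangle$ satisfies
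\[
y''(s)=-Q[\phi,u(s)]-BN\,y(s)=-\omega^2y(s),\qquad y'(0)=0 .
\]
The eigenvectors form a basis, hence $u(t)=\mathcal C_{S'}(t)\psi$.
\end{proof}

The next lemma is the central step of the proof.

\begin{lemma}\label{cancel}
Let $R\subset S$ and $n=|S\setminus R|$. If $N\leq n/16$, then
\begin{equation}\label{vanish}
\sum_{R\subset S'\subset S}(-1)^{|S\setminus S'|}\,\mathcal C_{S'}(t)=0\qquad\text{for }\ |t|<\frac{\ell\,n}{64\sqrt N}.
\end{equation}
\end{lemma}

\begin{proof}
By parity and continuity we may take $t>0$. Write $t=m\delta$ with $m$ an integer and $\delta<\ell/8$. Since $\cos(mx)$ is a polynomial of degree $m$ in $\cos x$, it suffices to show that the alternating sum of $\mathcal C_{S'}(\delta)^kP_{S'}$ vanishes for each $0\leq k\leq m$.

Partition $\Omega_S^N$ into finitely many invariant Borel sets $E^a$, each contained in the orbit of a ball of radius $\delta/2$ with centre $X^a$. Then
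\begin{equation}\label{paths}
\mathcal C_{S'}(\delta)^kP_{S'}=\sum_{a_0,\dots,a_k}\one_{E^{a_k}}\,\mathcal C_{S'}(\delta)\,\one_{E^{a_{k-1}}}\cdots\,\mathcal C_{S'}(\delta)\,\one_{E^{a_0}}P_{S'} .
\end{equation}
Fix a sequence $a_0,\dots,a_k$ whose term is nonzero for some $S'$. By lemma \ref{speed} i), we can choose successively points $X_j$ in the orbit of $X^{a_j}$ with $|X_j-X_{j-1}|\leq2\delta$. The polygonal line through these points has length at most $2t$. Its $N$ components are curves in $\R^3$, and by the Cauchy--Schwarz inequality their total length is at most $2t\sqrt N$.

Cut these curves into at most $N+4t\sqrt N/\ell$ pieces of length at most $\ell/2$. The closed $2\delta$-neighbourhood of a piece has diameter less than $\ell$, so it meets at most $8$ cells. Our assumptions give
\[
8\big(N+4t\sqrt N/\ell\big)<n .
\]
Hence some cell $\Box\in S\setminus R$ is at distance larger than $2\delta$ from all the curves.

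In the closure of each $E^{a_j}$, all particles are then at distance larger than $\delta$ from $\Box$. By lemma \ref{speed} ii), the chosen term of \eqref{paths} is the same for $S'\cup\{\Box\}$ and for $S'\setminus\{\Box\}$. These two sets have opposite signs in \eqref{vanish}, so the alternating sum of this term is zero.
\end{proof}

\section{The key estimate}\label{secKey}

We first bound the traces
\[
\tau_\bN(S)=\Tr_\bN e^{-\frac\beta2(\Ham_S+BN)},
\]
which increase with $S$.

\begin{lemma}\label{entropy}
There is $c_1\in(0,1)$, depending only on $q$ and $\gamma$, such that $x=c_1(L/\ell)^3$ satisfies $\sum_\bN x^N\tau_\bN(S)\leq e^{|S|}$ for every $S$.
\end{lemma}

\begin{proof}
Since $\Ham_S+BN\geq0$, $B\geq0$ and $\beta\geq L^2$, inequality \eqref{lower} gives
\[
\frac\beta2(\Ham_S+BN)\geq\frac{L^2}2(\Ham_S+BN)\geq\sum_i\Big(\mathfrak h_i-\frac1{2\kappa}\Big).
\]
Here $\mathfrak h$ is the operator on $L^2(\Omega_S;\C^q)$ obtained by restricting the form of $\frac\kappa2|Lp|^{1/2}$ to functions vanishing outside $\Omega_S$. Apply Jensen's inequality to each eigenfunction of $\mathfrak h$ in Fourier space, and sum using Bessel's inequality. This yields
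\[
\Tr e^{-\mathfrak h}\leq q\,\ell^3|S|\int\frac{dp}{(2\pi)^3}\,e^{-\frac\kappa2|Lp|^{1/2}}=C(\ell/L)^3|S| .
\]
Put $x'=xe^{1/(2\kappa)}$. By the min-max principle, the sum in the statement is at most the partition function of the ideal gas with one-body operator $\mathfrak h$ and fugacity $x'$. If $x'\leq\frac12$, this is at most $\exp(2x'\Tr e^{-\mathfrak h})$ for either statistics. It remains to take $c_1$ small.
\end{proof}

For $R\subset S$ define on $\Hi_\bN$
\[
W_\bN(R,S)=\sum_{R\subset S'\subset S}(-1)^{|S\setminus S'|}\,e^{-\beta(\Ham_{S'}+BN)}P_{S'} .
\]

\begin{prop}\label{key}
Let $\eps_0=10^{-6}$. The constant $c$ in \eqref{z0} can be chosen so that, for all $R\subset S$,
\begin{equation}\label{keyest}
\sum_\bN\big(2z_*e^{\beta B}\big)^N\,\|W_\bN(R,S)\|_1\leq e^{|R|}\,\eps_0^{\,|S\setminus R|}.
\end{equation}
\end{prop}

\begin{proof}
Let $n=|S\setminus R|$ and $W=W_\bN(R,S)$. We always have $\|W\|\leq2^n$, and $W=0$ if $N=0<n$. For $1\leq N\leq n/16$ we use
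\[
e^{-\beta s^2}=\int_\R\frac{e^{-t^2/4\beta}}{\sqrt{4\pi\beta}}\cos(ts)\,dt,\qquad\int_{|t|\geq t_0}\frac{e^{-t^2/4\beta}}{\sqrt{4\pi\beta}}\,dt\leq e^{-t_0^2/4\beta}.
\]
Since $\ell^2\geq\beta$, lemma \ref{cancel} gives $\|W\|\leq2^n\exp(-2^{-14}n^2/N)$.

To pass to the trace norm we use theorem \ref{McC}:
\[
\|W\|_1\leq\|W\|^{1/2}\Tr|W|^{1/2}\leq\|W\|^{1/2}\sum_{R\subset S'\subset S}\tau_\bN(S')\leq\|W\|^{1/2}\,2^n\,\tau_\bN(S).
\]

Choose $c=\frac12c_1e^{-A^2}$ with $A\geq1$, so that $2z_*e^{\beta B}=xe^{-A^2}$. If $N>n/16$, then $A^2N\geq An/16$. If $1\leq N\leq n/16$, then $A^2N+2^{-15}n^2/N\geq2^{-7}An$. So in all cases the $\bN$-th term of \eqref{keyest} is at most
\[
2^{3n/2}\,e^{-2^{-7}An}\,x^N\tau_\bN(S).
\]
By lemma \ref{entropy}, the sum is at most $e^{|R|}\big(2^{3/2}e^{1-2^{-7}A}\big)^n$. A large universal value of $A$ gives \eqref{keyest}.
\end{proof}

\section{Proof of the main results}\label{secProof}

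Two cells are adjacent if they touch, and a \emph{polymer} is a nonempty, finite, connected set of cells. We write $\bar S$ for the set of cells that touch a cell of $S$, so that $|\bar S|\leq27|S|$. At most $26^{2n}$ polymers of size $n$ contain a given cell, since each is covered by a walk around a spanning tree. Our choice of $\eps_0$ ensures that
\begin{equation}\label{count}
\sum_{n\geq1}\big(26^2e^2\eps_0\big)^n\leq\frac1{27}.
\end{equation}

\begin{proof}[Proof of theorem \ref{main1}]
Define
\[
\zeta(S)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}Z(S')=\sum_\bN z^\bN e^{\beta BN}\Tr W_\bN(\emptyset,S).
\]
By proposition \ref{key}, $\zeta(S)$ is analytic in the polydisc and $|\zeta(S)|\leq\eps_0^{|S|}$. M\"obius inversion gives $Z(\Lambda)=\sum_{S\subset\Lambda}\zeta(S)$. By lemma \ref{factor}, $\zeta(S)$ is the product of its values on the connected components of $S$.

In view of \eqref{count}, theorem \ref{KP} applies. Hence $Z(\Lambda)\neq0$ for every finite $\Lambda$, and
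\begin{equation}\label{logZ}
\log Z(\Lambda)=\sum_{U\subset\Lambda}\Phi(U),\qquad\sum_{U\ni\Box}|\Phi(U)|\,e^{|U|}\leq1 .
\end{equation}
Here $U$ runs over polymers, and $\Phi(U)$ is analytic in $z$ and invariant under lattice translations. It follows that, uniformly in the polydisc,
\[
\frac{\log Z(\Lambda)}{|\Lambda|}=\frac1{|\Lambda|}\sum_{\Box\in\Lambda}\ \sum_{\Box\in U\subset\Lambda}\frac{\Phi(U)}{|U|}\ \longrightarrow\ \sum_{U\ni\Box_0}\frac{\Phi(U)}{|U|},
\]
where $\Box_0$ is any cell. The limit has modulus at most $1$. This proves the first part of the theorem.

Let $\lambda=\sqrt{4\pi\beta}$ and $F=\lambda^3\beta p$, so that $|F|\leq(4\pi)^{3/2}$. The linear part of $F$ is $\sum_sz_s$, as one sees from the heat trace of the Dirichlet Laplacian in a large cube. By Cauchy's estimates, the second derivatives of $F$ are $O(z_*^{-2})$ for $\max_s|z_s|\leq z_*/2$. The equations for the fugacities read
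\[
z_s=\frac{\lambda^3\rho_s}{\partial_{z_s}F(z)},\qquad s=1,\dots,q .
\]
If $\eta>0$ is small, depending only on $q$, and $\lambda^3|\rho_s|<\eta z_*^2$ for all $s$, the right-hand side is a contraction of the polydisc $\max_s|z_s|\leq2\eta z_*^2$. Its fixed point is analytic in $\rho$, and it is positive when $\rho$ is. Thus $p$ is an analytic function of the densities in the stated region.
\end{proof}

\begin{proof}[Proof of theorem \ref{main2}]
Let $O$ conserve the total particle number and act on the Fock space over the cells of $R$. Suppose that its norm on the $N$-particle space is at most $C_O2^N$. For $S\supset R$ put
\[
Z_O(S)=\sum_\bN z^\bN\Tr_\bN\big(Oe^{-\beta\Ham_S}P_S\big),\qquad\zeta_O(S)=\sum_{R\subset S'\subset S}(-1)^{|S\setminus S'|}Z_O(S').
\]
By proposition \ref{key},
\begin{equation}\label{zetaO}
|\zeta_O(S)|\leq C_O\,(e/\eps_0)^{|R|}\,\eps_0^{|S|}.
\end{equation}
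Let $\mathcal S(R)$ be the family of finite sets $S\supset R$ all of whose components meet $R$. Assigning each component to one of the cells of $R$ that it contains, we get from \eqref{count}
\begin{equation}\label{countR}
\sum_{S\in\mathcal S(R)}(e^2\eps_0)^{|S|}\leq2^{|R|}.
\end{equation}

We have $Z_O(\Lambda)=\sum_{R\subset S\subset\Lambda}\zeta_O(S)$. By lemma \ref{factor}, each component of $S$ that does not meet $R$ contributes a factor $\zeta$. Summing over these components gives
\begin{gather}
\langle O\rangle_\Lambda=\sum_{S\in\mathcal S(R),\,S\subset\Lambda}\zeta_O(S)\,\vartheta_\Lambda(S),\label{expO}\\
\vartheta_\Lambda(S)=\frac{Z(\Lambda\setminus\bar S)}{Z(\Lambda)}=\exp\Big(-\sum_{U\subset\Lambda,\ U\cap\bar S\neq\emptyset}\Phi(U)\Big).\label{ratio}
\end{gather}
For positive fugacities $Z$ is increasing in the set of cells, so $0<\vartheta_\Lambda\leq1$.

\smallskip
i) Let $u,v$ be normalized and supported in $\Box_1\times\dots\times\Box_k$ and $\Box'_1\times\dots\times\Box'_k$ respectively. The operator $O=a(v)^*a(u)$ has norm at most $N^k$ on the $N$-particle space. We apply \eqref{expO}, with $R$ the set of all these cells.

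For $S'\subset S$, the operator $e^{-\beta\Ham_{S'}}$ conserves the number of particles in each component of $S$. Hence $\zeta_O(S)=0$ unless each component contains as many of the $\Box_j$ as of the $\Box'_j$, counted with multiplicity. So only sets $S\in\mathcal S(R_0)$, with $R_0=\{\Box_1,\dots,\Box_k\}$, contribute to \eqref{expO}.

A given $S$ contains at most $|S|^k$ tuples $(\Box'_1,\dots,\Box'_k)$. Therefore, for fixed $(\Box_1,\dots,\Box_k)$, the norms of the corresponding blocks of $\Gamma^{(k)}_\Lambda$ add up to at most
\[
C_k\sum_{S\in\mathcal S(R_0)}|S|^k\eps_0^{|S|}\leq C_k' ,
\]
by \eqref{zetaO} and \eqref{countR}. Since $\Gamma^{(k)}_\Lambda$ is self-adjoint, the Schur test gives $\|\Gamma^{(k)}_\Lambda\|\leq C'_k$.

\smallskip
ii) By \eqref{logZ} and \eqref{ratio}, $\vartheta_\Lambda(S)$ has a limit $\vartheta(S)$. Then \eqref{expO} converges by dominated convergence.

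For the decay we may assume $d\geq100$. In the expansion of $\langle OO'\rangle$ discard the sets with $|S|\geq d/8$. In that of $\langle O\rangle\langle O'\rangle$ discard the pairs with $|S_1|+|S_2|\geq d/8$. By \eqref{zetaO} and \eqref{countR}, the error is at most $C\|O\|\|O'\|e^{-d/4}$.

The remaining sets $S$ are exactly the unions $S_1\cup S_2$ of the remaining pairs $S_1\in\mathcal S(R)$, $S_2\in\mathcal S(R')$. The distance between $\bar S_1$ and $\bar S_2$ is at least $d\ell/2$, so $\zeta_{OO'}(S)=\zeta_O(S_1)\zeta_{O'}(S_2)$ by lemma \ref{factor}. A polymer meeting both $\bar S_1$ and $\bar S_2$ has at least $d/4$ cells. Hence \eqref{logZ} and \eqref{ratio} give
\[
\vartheta(S)=\vartheta(S_1)\vartheta(S_2)\big(1+O(d\,e^{-d/4})\big).
\]
Summing over $S_1$ and $S_2$ completes the proof.
\end{proof}

\begin{proof}[Proof of corollary \ref{Tc}]
If $T\geq\alpha_-^2$, then $L=\ell=\sqrt\beta$ in \eqref{lengths}, and $\beta B\leq1/\kappa$ by \eqref{lower}. Thus $z_*$ is bounded below by a universal constant. By the last part of the proof of theorem \ref{main1}, all positive densities with $\rho_s\beta^{3/2}$ below a universal constant are attained at fugacities $0<z_s<z_*$.
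\end{proof}

\appendix
\section{Three general results}

\begin{theo}[Sikora \cite{S}; see also \cite{CS}]\label{Sik}
Let $H\geq0$ be self-adjoint on $L^2$ of a metric measure space. Suppose that $\|\one_{F'}e^{-sH}\one_F\|\leq\exp(-\operatorname{dist}(F,F')^2/4s)$ for all open sets $F,F'$ and all $s>0$. Then $\one_{F'}\cos(t\sqrt H)\one_F=0$ whenever $|t|<\operatorname{dist}(F,F')$.
\end{theo}

\begin{theo}[McCarthy \cite{M}]\label{McC}
For compact operators $A_1,A_2$ and $0<r\leq1$,
\[
\Tr|A_1+A_2|^r\leq\Tr|A_1|^r+\Tr|A_2|^r .
\]
\end{theo}

\begin{theo}[Koteck\'y and Preiss \cite{KP}]\label{KP}
Let $\zeta$ be a complex function on polymers such that, for every polymer $S$,
\[
\sum_{S':\,S'\cap\bar S\neq\emptyset}|\zeta(S')|\,e^{2|S'|}\leq|S| .
\]
Let $Z(\Lambda)$ be the sum of $\prod_j\zeta(S_j)$ over all families of polymers $S_j\subset\Lambda$ that do not touch each other. Then $Z(\Lambda)\neq0$ and \eqref{logZ} holds. Here $\Phi(U)$ is the sum of the weights of the clusters with union $U$, and it depends only on the numbers $\zeta(S)$ with $S\subset U$, analytically.
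\end{theo}

\begin{thebibliography}{99}
\small
\bibitem{AGHH} S. Albeverio, F. Gesztesy, R. H{\o}egh-Krohn, H. Holden, \emph{Solvable Models in Quantum Mechanics}, 2nd ed., AMS Chelsea, 2005.
\bibitem{AHS} S. Albeverio, R. H{\o}egh-Krohn, L. Streit, Energy forms, Hamiltonians, and distorted Brownian paths, \emph{J. Math. Phys.} 18 (1977), 907--917.
\bibitem{BCFT} G. Basti, C. Cacciapuoti, D. Finco, A. Teta, Three-body Hamiltonian with regularized zero-range interactions in dimension three, \emph{Ann. Henri Poincar\'e} 24 (2023), 223--276.
\bibitem{BF} D. Brydges, P. Federbush, The cluster expansion in statistical mechanics, \emph{Commun. Math. Phys.} 49 (1976), 233--246.
\bibitem{C} Y. Castin, Open questions for strongly interacting Fermi gases with zero-range interactions, \emph{C. R. Physique} 26 (2025).
\bibitem{CW} Y. Castin, F. Werner, Le troisi\`eme coefficient du viriel du gaz de Bose unitaire, \emph{Can. J. Phys.} 91 (2013), 382--389.
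\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, \emph{J. Differential Geom.} 17 (1982), 15--53.
\bibitem{CS} T. Coulhon, A. Sikora, Gaussian heat kernel upper bounds via the Phragm\'en--Lindel\"of theorem, \emph{Proc. London Math. Soc.} 96 (2008), 507--544.
\bibitem{DFT} G. Dell'Antonio, R. Figari, A. Teta, Hamiltonians for systems of $N$ particles interacting through point interactions, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 60 (1994), 253--290.
\bibitem{FeT1} D. Ferretti, A. Teta, Regularized zero-range Hamiltonian for a Bose gas with an impurity, arXiv preprint, February 2022.
\bibitem{FeT2} D. Ferretti, A. Teta, Hamiltonian for a Bose gas with contact interactions, arXiv:2403.12594.
\bibitem{FeT3} D. Ferretti, A. Teta, Hamiltonians for quantum systems with contact interactions, arXiv:2407.06876.
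\bibitem{FiT} D. Finco, A. Teta, Quadratic forms for the fermionic unitary gas model, \emph{Rep. Math. Phys.} 69 (2012), 131--159.
\bibitem{G} J. Ginibre, Reduced density matrices of quantum gases. I, \emph{J. Math. Phys.} 6 (1965), 238--251.
\bibitem{HVR} T. Hazra, N. Verma, M. Randeria, Bounds on the superconducting transition temperature: applications to twisted bilayer graphene and cold atoms, \emph{Phys. Rev. X} 9 (2019), 031049.
\bibitem{HM} T.-L. Ho, E. J. Mueller, High temperature expansion applied to fermions near Feshbach resonance, \emph{Phys. Rev. Lett.} 92 (2004), 160404.
\bibitem{KP} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, \emph{Commun. Math. Phys.} 103 (1986), 491--498.
\bibitem{L} E. H. Lieb, Two theorems on the Hubbard model, \emph{Phys. Rev. Lett.} 62 (1989), 1201--1204.
\bibitem{LHD} X.-J. Liu, H. Hu, P. D. Drummond, Virial expansion for a strongly correlated Fermi gas, \emph{Phys. Rev. Lett.} 102 (2009), 160401.
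\bibitem{M} C. A. McCarthy, $c_p$, \emph{Israel J. Math.} 5 (1967), 249--271.
\bibitem{MF} R. A. Minlos, L. D. Faddeev, On the point interaction for a three-particle system in quantum mechanics, \emph{Soviet Phys. Dokl.} 6 (1962), 1072--1074.
\bibitem{MS1} T. Moser, R. Seiringer, Stability of a fermionic $N+1$ particle system with point interactions, \emph{Commun. Math. Phys.} 356 (2017), 329--355.
\bibitem{MS2} T. Moser, R. Seiringer, Stability of the $2+2$ fermionic system with point interactions, \emph{Math. Phys. Anal. Geom.} 21 (2018), 19.
\bibitem{N} S. Nascimb\`ene, N. Navon, K. J. Jiang, F. Chevy, C. Salomon, Exploring the thermodynamics of a universal Fermi gas, \emph{Nature} 463 (2010), 1057--1060.
\bibitem{PU} S. Poghosyan, D. Ueltschi, Abstract cluster expansion with applications to statistical mechanical systems, \emph{J. Math. Phys.} 50 (2009), 053509.
\bibitem{S} A. Sikora, Riesz transform, Gaussian bounds and the method of wave equation, \emph{Math. Z.} 247 (2004), 643--662.
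\bibitem{TV} A. Triay, F. L. A. Visconti, Stability of attractive 3D Bose gases with repulsive three-body interactions, arXiv:2610.37565.
\bibitem{Y} C. N. Yang, Concept of off-diagonal long-range order and the quantum phases of liquid He and of superconductors, \emph{Rev. Mod. Phys.} 34 (1962), 694--704.
\end{thebibliography}

\end{document}
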